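\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\ep{\epsilon}\def\p{\partial}\def\na{\nabla}\def\ng{\nabla_\Gamma}
\def\cE{\mathcal E}\def\cD{\mathcal D}\def\cN{\mathcal N}
\def\cL{\mathcal L}\def\cK{\mathcal K}\def\cG{\mathcal G}
\def\fq{\mathfrak q}\def\bP{\overline P}\def\ls{\lesssim}\def\lp{\preccurlyeq}

\title{Failure of the low Mach number limit for the full compressible Navier--Stokes system with Dirichlet boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the low Mach number limit can fail for a viscous, heat conducting ideal gas between no-slip walls at a prescribed temperature, even for \emph{well-prepared} data. For every gas we construct a smooth bounded domain and a state of rest which is a solution for all Mach numbers $\ep$, and whose perturbations grow at a rate of order $\ep^{-1/2}$. Smooth perturbations of size $e^{-c/\sqrt\ep}$ then produce, near any prescribed positive time, a kinetic energy that tends to infinity as $\ep\to0$. In an arbitrary smooth bounded domain, every wall temperature that is not locally constant leads to unbounded kinetic energy for some data converging smoothly to prepared data. The cause is the oscillating boundary layer, which damps sound in the isentropic case and amplifies it here. This gives a nonlinear proof of the thermoacoustic instability.
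\end{abstract}
\maketitle

\section{Introduction and background}

This paper concerns the behaviour, for small Mach number $\ep$, of the scaled full Navier--Stokes system
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\p_t\rho+\div(\rho u)=0,\\
&\rho(\p_tu+u\cdot\na u)+\ep^{-2}\na P=\cL u,\qquad P=\rho\theta,\\
&c_v\rho(\p_t\theta+u\cdot\na\theta)+P\div u=\kappa\Delta\theta+\ep^2\Phi,
\end{aligned}\right.
\end{equation}
in a smooth bounded domain $\Omega\subset\mathbb R^3$, with the Dirichlet conditions
\begin{equation}\label{BC}
u|_{\p\Omega}=0,\qquad\theta|_{\p\Omega}=\theta_b .
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$. The wall temperature $\theta_b$ is smooth, positive and independent of $t$ and $\ep$. We have set
\[
\cL=\mu\Delta+(\mu+\lambda)\na\div,\qquad\Phi=\tfrac\mu2|\na u+\na u^t|^2+\lambda(\div u)^2,\qquad c_v=\tfrac1{\gamma-1},\quad c_p=\gamma c_v .
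\]
By a \emph{gas} we mean a fixed choice of the constants $\gamma>1$, $\kappa>0$, $\mu>0$ and $\lambda\ge-2\mu/3$.

Formally, the pressure becomes a function $\bP(t)$ of time alone as $\ep\to0$, and one arrives at the low Mach number model \cite{Pao}
\begin{equation}\label{LM}
\left\{\begin{aligned}
&\rho(\p_tv+v\cdot\na v)+\na\pi=\cL v,\qquad\rho\theta=\bP,\\
&c_p\rho(\p_t\theta+v\cdot\na\theta)=\kappa\Delta\theta+\bP',\qquad\gamma\bP\div v=(\gamma-1)\kappa\Delta\theta-\bP'.
\end{aligned}\right.
\end{equation}
With the conditions \eqref{BC}, this is the usual model for slow flows in strongly heated cavities. It contains no sound. One expects it to describe \eqref{NSF} at least for well-prepared data, that is, for data which carry almost no sound. \emph{We prove that this expectation is false when the walls are heated unevenly.}

We begin with the known results for isentropic flows. The limit for well-prepared strong solutions goes back to Ebin \cite{Eb} and Klainerman--Majda \cite{KM}. For ill-prepared weak solutions with the no-slip condition, Desjardins, Grenier, Lions and Masmoudi \cite{DGLM} showed that a boundary layer of width $\sqrt\ep$ generically damps the acoustic waves. Uniform estimates for ill-prepared strong solutions were obtained by Masmoudi, Rousset and Sun \cite{MRS} under a slip condition. Masmoudi, Sun, Wang and Zhang \cite{MSWZ} treated the no-slip condition in a slab with vanishing vertical viscosity, where the same damping appears in the equation of the leading profile. Their paper is our starting point. It notes that the uniform theory of the non-isentropic system had no counterpart for Dirichlet conditions.

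For non-isentropic flows, M\'etivier and Schochet \cite{MS} treated the Euler system. Alazard \cite{Al} proved uniform estimates and convergence for \eqref{NSF} in the whole space, with temperature variations of order one. In bounded domains, uniform estimates are due to Ju--Ou \cite{JO} and Sun \cite{Sun} for slip conditions. The closest result is that of Gu, Jiang, Ju and Ou \cite{GJJO}, who justify the limit for well-prepared data with no-slip, thermally \emph{insulated} walls. For a prescribed wall temperature, the limit has been justified when $\theta_b$ varies by $O(\ep)$ \cite{BFO,FF}, and for a class of steady flows \cite{HWW}. Damping by viscous and thermal layers around a constant state appears in \cite{JM}. All these results are positive, and we know of no earlier counterexample for well-prepared data.

The mechanism we use is well known in physics. Rayleigh \cite{Ra} explained that a sound wave is sustained if the gas receives heat while it is compressed. Kramers \cite{Kr} and Rott \cite{Ro} developed the formal linear theory for tubes with a temperature gradient along the wall; see also \cite{Sw}. To turn this into a statement about the singular limit, two problems have to be solved:

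(1) the construction of states in which the amplification exceeds the viscous and thermal losses;

(2) the control of the nonlinear solution, from an arbitrarily small amplitude to a large one.

\noindent The second is the harder one. The singular part of \eqref{NSF} is not skew-symmetric, and the no-slip layer rules out a uniform Lipschitz bound on $u$. Moreover, high frequencies must be shown to grow more slowly than the amplified wave.

\subsection{The growth rate of an acoustic mode}
Let $\theta_*\in C^\infty(\overline\Omega)$ be positive and equal to $\theta_b$ on $\p\Omega$, and put $\rho_*=1/\theta_*$. The acoustic \emph{modes} of this state, with frequency $\omega>0$, are the solutions of
\begin{equation}\label{mode}
-\gamma\div(\theta_*\na\varphi)=\omega^2\varphi,\qquad\p_n\varphi|_{\p\Omega}=0 .
\end{equation}
Let $\mathrm{Pr}=\mu c_p/\kappa$ be the Prandtl number, $\beta=(1+\sqrt{\mathrm{Pr}})^{-1}$, and $\ng$ the gradient on $\p\Omega$. For complex $\varphi$ define
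\begin{equation}\label{q}
\begin{gathered}
\fq_\omega(\varphi)=\int_{\p\Omega}\sqrt{\theta_b}\Big[\gamma\sqrt\mu\,\theta_b|\ng\varphi|^2+\sqrt{\kappa/c_p}\,\big((\gamma-1)\omega^2|\varphi|^2-\gamma\beta\,\bar\varphi\,\ng\varphi\cdot\ng\theta_b\big)\Big],\\
\cG_\omega(\varphi)=-\tfrac12\omega^{-3/2}\Re\big(e^{i\pi/4}\fq_\omega(\varphi)\big).
\end{gathered}
\end{equation}
We shall see that a simple mode with $\|\varphi\|_{L^2}=1$ has amplitude proportional to $\exp(\cG_\omega(\varphi)t/\sqrt\ep)$ at leading order. We call $\cG_\omega(\varphi)$ its \emph{rate}. The mode is \emph{amplified} if its rate is positive, that is, if $\fq_\omega(\varphi)<0$.

The first term of $\fq_\omega$ is the viscous damping of \cite{DGLM,MSWZ}, and the second is the thermal damping. The third has no sign. For a tube, \eqref{q} is the thin-layer formula of \cite{Ro,Sw}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{om0}
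\cG_\omega\le0\qquad\text{if }\ \omega^2\ge\omega_0^2:=\frac{c_p\beta^2}{2\sqrt{\mathrm{Pr}}}\max_{\p\Omega}\frac{|\ng\theta_b|^2}{\theta_b}.
\end{equation}

\subsection{Main results}
All our initial data have the form
\begin{equation}\label{data}
(\rho,u,\theta)|_{t=0}=\big((1+\ep p_0)\rho_*,\,u_0,\,\theta_*\big),\qquad\int_\Omega p_0=0,\quad u_0|_{\p\Omega}=0 .
\end{equation}
If $\theta_*$ is harmonic, then $(\rho_*,0,\theta_*)$ is a stationary solution of \eqref{NSF} for every $\ep$, and also of \eqref{LM}. Below, $\alpha>0$ is a small absolute constant, and solutions are the unique strong solutions described in Section 3.

\begin{thm}[Failure of the limit for well-prepared data]\label{thmA}
For every gas there exist a smooth bounded domain $\Omega$, a positive harmonic function $\theta_*\in C^\infty(\overline\Omega)$, a function $\psi\in C_c^\infty(\Omega)$ and $\sigma>0$ with the following property. Given $t_0>0$, take
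\[
p_0=e^{-\sigma t_0/\sqrt\ep}\,\psi,\qquad u_0=0 .
\]
Then there are times $t_\ep\to t_0$ such that, for small $\ep$, the solution of \eqref{NSF}, \eqref{BC}, \eqref{data} exists on $[0,t_\ep]$ and
\begin{equation}\label{blow}
\|u(t_\ep)\|_{L^2(\Omega)}\ge\ep^{-\alpha/2}.
\end{equation}
\end{thm}

These data are exponentially close to a state of rest in every $C^k$ norm, and they satisfy the compatibility conditions of all orders. The model \eqref{LM} predicts $v\equiv0$ for them.

Theorem \ref{thmA} follows from a general criterion. Let $G$ be a group of rotations preserving $\Omega$ and $\theta_*$, possibly the trivial group. We consider only $G$-invariant data and modes, and \emph{simple} means simple among $G$-invariant functions.

\begin{thm}[Nonlinear thermoacoustic instability]\label{thmB}
Let $\theta_*$ be harmonic. Assume that all frequencies $\omega\le\omega_0$ are simple and that some mode is amplified. Let $\sigma>0$ be the largest rate. Let $\psi$ be smooth, $G$-invariant, of mean zero, and not orthogonal to all modes of rate $\sigma$. Then there is $\ep_0>0$ such that, for $\ep\le\ep_0$ and \emph{every} $a\in(0,1]$, the solution with $(p_0,u_0)=(a\psi,0)$ exists on $[0,t_\ep]$ and satisfies \eqref{blow}, where
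\[
t_\ep=(1+o(1))\,\frac{\sqrt\ep}\sigma\,\log\frac{\ep^{-\alpha}}a\qquad\text{as }\ep\to0,\text{ uniformly in }a .
\]
\end{thm}

When the initial temperature is not required to be harmonic, neither a special domain nor a large variation of $\theta_b$ is needed.

\begin{thm}[Arbitrary domains and wall temperatures]\label{thmC}
Let the gas and $\Omega$ be arbitrary, and assume that $\theta_b$ is not locally constant. There are smooth $\theta_*,v_0,\varphi$, independent of $\ep$, with
\begin{equation}\label{prep}
\gamma\div v_0=(\gamma-1)\kappa\Big(\Delta\theta_*-\frac1{|\Omega|}\int_\Omega\Delta\theta_*\Big),\qquad v_0|_{\p\Omega}=0,
\end{equation}
such that, for small $\ep$, the solution with $(p_0,u_0)=(\ep^\alpha\varphi,v_0)$ exists up to a time $t_\ep\le C\sqrt\ep|\log\ep|$ at which \eqref{blow} holds.
\end{thm}

\begin{rmk}
Condition \eqref{prep} is the constraint in \eqref{LM}. The assumption on $\theta_b$ is necessary for amplification. Indeed, if $\ng\theta_b=0$, then $\fq_\omega(\varphi)>0$ for every $\theta_*$ and every mode, because a Neumann eigenfunction cannot vanish identically on $\p\Omega$.
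\end{rmk}

\begin{rmk}
The instability is measured in the energy norm, unlike the boundary layer instability of Grenier \cite{Gr}, which is small in $L^2$. It excludes any uniform bound, and any convergence, in $L^\infty_tL^2_x$. We do not follow the solutions beyond $t_\ep$, so we make no claim about saturation or about convergence in time-averaged topologies. The data of Theorem \ref{thmC} are prepared only up to $O(\ep^\alpha)$.
\end{rmk}

\textbf{Organization of the paper.} Section 2 constructs the amplified modes. Section 3 introduces the energy functionals and states the two main estimates, which are proved in Sections 4 and 5. The theorems are deduced in Section 6.

\section{Construction of the amplified modes}

Put $f=\theta_b^{3/2}$. For real $\varphi$ we have $\fq_\omega(\varphi)=\fq^0(\varphi)+\omega^2\fq^1(\varphi)$, where
\[
\fq^0(\varphi)=\int_{\p\Omega}\big(c_1f|\ng\varphi|^2-c_2\varphi\,\ng\varphi\cdot\ng f\big),\qquad\fq^1(\varphi)=c_3\int_{\p\Omega}\sqrt{\theta_b}\,\varphi^2,
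\]
and $c_1,c_2,c_3>0$ depend only on the gas. In both constructions we make $\fq^0$ negative and $\omega$ small.

\subsection{A state of rest in a thin shell}
\begin{prop}\label{shell}
For every gas there are $\Omega$ and a harmonic $\theta_*$ satisfying the assumptions of Theorem \ref{thmB}, with $G$ the group of rotations about the $x_3$-axis.
\end{prop}
\begin{proof}
We first work on the unit sphere, with functions of $\xi=x_3\in[-1,1]$ and the temperature $\vartheta(\xi)=\xi^{2m}+c$. For the function $\xi$ itself, an integration by parts gives
\[
\fq^0(\xi)=2\pi\int_{-1}^1\vartheta^{3/2}\big[c_1(1-\xi^2)+c_2(1-3\xi^2)\big]d\xi .
\]
The bracket is negative near $\pm1$. Hence $\fq^0(\xi)<0$ if $m$ is large and then $c>0$ is small. Fix $\omega>0$ so small that $\fq_\omega(\xi)<0$. By changing the slope of $\xi$ very close to $\pm1$, we obtain a smooth odd function $\varphi_0$ with
\[
\varphi_0'>0,\qquad2\gamma\vartheta(1)\varphi_0'(1)=\omega^2\varphi_0(1),\qquad\fq_\omega(\varphi_0)<0 .
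\]
Let $F>0$ solve $F'/F=-\omega^2\varphi_0/(\gamma(1-\xi^2)\vartheta\varphi_0')$ on $(-1,1)$. The right side has simple poles of residue $1$ at $\pm1$. Therefore $w=F/((1-\xi^2)\vartheta\varphi_0')$ is smooth and positive on $[-1,1]$, and
\begin{equation}\label{SL}
-\gamma\big((1-\xi^2)w\vartheta\varphi_0'\big)'=\omega^2w\varphi_0 .
\end{equation}

Let $\theta_*$ be the harmonic polynomial equal to $\vartheta(x_3)$ on the sphere. Extend $w$ and $\varphi_0$ homogeneously of degree zero, and put
\[
\Omega_h=\{1<|x|<1+hw\}.
\]
For small $h$, $\theta_*$ is positive on $\overline\Omega_h$. In the coordinates $(x/|x|,\varrho)$ given by $|x|=1+h\varrho w$, the Rayleigh quotient of \eqref{mode} penalizes $\p_\varrho$ by a factor $h^{-2}$. On functions independent of $\varrho$ it converges to the quotient of \eqref{SL}. As usual for thin domains \cite{HR}, compactness and the min-max principle show that each axisymmetric eigenvalue converges to the corresponding eigenvalue of \eqref{SL}, and that the eigenfunctions converge in energy.

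The spectrum of \eqref{SL} is simple, and $\omega_0$ stays bounded as $h\to0$. Thus all frequencies $\le\omega_0$ are simple for small $h$. Moreover there are modes $\varphi_h$, with $\omega_h\to\omega$, such that $v=\varphi_h-\varphi_0$ satisfies
\[
\|v\|_{H^1(\Omega_h)}=o(h^{1/2}),\qquad\|\Delta v\|_{L^2(\Omega_h)}=O(h^{1/2}),\qquad\|\p_nv\|_{L^\infty(\p\Omega_h)}=O(h).
\]
The field $X=(|x|-1-hw/2)x/|x|$ satisfies $|X|\ls h$ and $|\na X|\ls1$, and $X\cdot n\gtrsim h$ on $\p\Omega_h$. Integrating the divergences of $Xv^2$ and of $X|\na v|^2-2(X\cdot\na v)\na v$ (Rellich's identity), we get
\[
h\int_{\p\Omega_h}(v^2+|\na v|^2)\ls\|v\|_{H^1}^2+h\|\na v\|_{L^2}\|\Delta v\|_{L^2}+h\int_{\p\Omega_h}|\p_nv|^2=o(h).
\]
Hence $\fq_{\omega_h}(\varphi_h)\to2\fq_\omega(\varphi_0)<0$, and we take $\Omega=\Omega_h$ with $h$ small.
\end{proof}

\subsection{A cold spot in an arbitrary domain}
\begin{prop}\label{spot}
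If $\theta_b$ is not locally constant, it has a smooth positive extension $\theta_*$ with a simple amplified mode.
\end{prop}
\begin{proof}
\underline{Choice of the spot.} Let $H$ be harmonic in $\Omega$, of mean zero, with $\p_nH=\Delta_\Gamma f$. Since $\Delta_\Gamma f\not\equiv0$, there is $x_0\in\Omega$ with $H(x_0)>0$. Put $B=B(x_0,r)$ and $D=\Omega\setminus\overline B$. Let $H_r$ be harmonic and of mean zero in $D$, with Neumann data $\Delta_\Gamma f$ on $\p\Omega$ and $0$ on $\p B$. Extend it harmonically to $B$.

The difference $v=H_r-H$ satisfies $\int_D|\na v|^2=\int_B\na H\cdot\na v$. Since $v$ is harmonic in $B$, scaling gives $\|\na v\|_{L^2(B)}\ls\|\na v\|_{L^2(D)}$. Thus $\|v\|_{H^1}\ls r^{3/2}$, and $|v(x_0)|\ls r^{-1/2}\|v\|_{L^6}\ls r$. Fix $r$ so small that $H_r(x_0)>0$.

\underline{A mode with $\fq^0<0$.} Let $A_\nu=1$ in $D$ and $A_\nu=\nu$ in $B$. As $\nu\downarrow0$, the forms $\nu^{-1}\int A_\nu|\na\varphi|^2$ increase to the form $\int_B|\na\varphi|^2$ on the $H^1$ functions that are constant in $D$. By compactness, their eigenvalues and eigenspaces converge to those of the limit problem
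\[
-\Delta\varphi=k^2\varphi\ \text{ in }B,\qquad\varphi\text{ constant in }D,\qquad\int_\Omega\varphi=0 .
\]
Let $j>\pi$ be the first positive root of $\tan x=x$. For $kr<j$ every solution is radial, since its nonradial part would be a Dirichlet eigenfunction of $B$. The radial solution with boundary value $1$ has integral $4\pi r(1-kr\cot kr)/k^2$ over $B$. This goes from $-\infty$ to $0$ as $kr$ goes from $\pi$ to $j$, so it takes the value $-|D|$. We obtain a simple eigenvalue $k^2$ whose eigenfunction $\varphi_0$ is radial in $B$ and equal to $1$ in $D$.

For small $\nu$ there are therefore simple eigenpairs with $k_\nu\to k$, $\varphi_\nu\to\varphi_0$ in $H^1$, and
\[
\int_D\na\varphi_\nu\cdot\na\xi=\nu\Big(k_\nu^2\int_\Omega\varphi_\nu\xi-\int_B\na\varphi_\nu\cdot\na\xi\Big),\qquad\xi\in H^1(\Omega).
\]
Take for $\xi$ an extension of $\varphi_\nu|_D$ minus its mean. This gives $\|\na\varphi_\nu\|_{L^2(D)}\ls\nu$, and then $\|\ng\varphi_\nu\|_{L^2(\p\Omega)}\ls\nu$ by elliptic regularity. Next take $\xi=H_r$. We have $\int_B\na\varphi_0\cdot\na H_r=0$, and the mean value property gives $\int_\Omega\varphi_0H_r=-|D|H_r(x_0)$. Consequently
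\[
\int_{\p\Omega}\ng\varphi_\nu\cdot\ng f=-\int_D\na\varphi_\nu\cdot\na H_r=\nu\big(k^2|D|H_r(x_0)+o(1)\big).
\]
Since $\varphi_\nu\to1$ in $L^2(\p\Omega)$, it follows that $\fq^0(\varphi_\nu)=-\nu(c_2k^2|D|H_r(x_0)+o(1))$. Fix $\nu$ so that this is negative. For a constant $c>0$, the coefficient $cA_\nu$ has the mode $\varphi_\nu$ with $\omega^2=\gamma c\nu k_\nu^2$. Fix $c$ so small that $\fq_\omega(\varphi_\nu)<0$.

\underline{Adjusting the boundary value.} Let $d$ be the distance to $\p\Omega$, and let $\chi$ be a cutoff with $\chi(0)=1$ and $0\le\chi\le1$. Choose smooth functions $\theta^m$, uniformly bounded above and below, such that $\theta^m\to cA_\nu$ almost everywhere and $\theta^m=c+(\theta_b-c)\chi(md)$ in a fixed neighbourhood of $\p\Omega$. For large $m$ they have simple modes $\varphi^m\to\varphi_\nu$ in $H^1$, with frequencies tending to $\omega$.

The tangential derivatives of $\theta^m$ are uniformly bounded near $\p\Omega$. Tangential difference quotients therefore bound $\varphi^m|_{\p\Omega}$ in $H^{3/2}(\p\Omega)$. So the traces converge in $H^1(\p\Omega)$, and $\theta_*=\theta^m$ works for large $m$.
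\end{proof}

\section{Energy functionals and main strategy}

In Sections 3--5 the function $\theta_*$ is fixed and need not be harmonic. We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$ and $\|\cdot\|_*$ for that of $H^1(\Omega)'$. We put $Q_T=(0,T)\times\Omega$ and $W^{2,1}_r=L^r_TW^{2,r}\cap W^{1,r}_TL^r$. Besides standard estimates for the Laplace, Lam\'e and Stokes operators, we use two known results.

\emph{Local theory} \cite{VZ}. For $H^2$ data satisfying \eqref{BC}, with positive density and temperature, there is a unique local solution of \eqref{NSF}--\eqref{BC} with
\[
(\rho,u,\theta)\in C_TH^2,\quad\rho_t\in C_TH^1,\quad(u,\theta)\in L^2_TH^3,\quad(u_t,\theta_t)\in C_TL^2\cap L^2_TH^1_0 .
\]
It continues as long as the $H^2$ norms stay bounded and $\rho,\theta$ stay away from zero. By uniqueness, it is $G$-invariant if the data are.

\emph{Maximal regularity} (\cite[Ch.~IV]{LSU} and \cite[\S3]{Da}). Let $1<r<\infty$ and $H\in L^r(Q_T)$. Consider, with zero initial and boundary values, the problems
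\[
c_p\rho_*w_t-\kappa\Delta w=H\qquad\text{and}\qquad\rho_*w_t-\mu\Delta w+\na\pi=H,\quad\div w=0 .
\]
Both are uniquely solvable, with $\|w\|_{W^{2,1}_r}+\|\na\pi\|_{L^r(Q_T)}\ls\|H\|_{L^r(Q_T)}$. The constant is independent of $T$, because both generators have compact resolvent and negative spectrum. By a Neumann series, $\rho_*$ can be replaced by any function uniformly close to it.

\subsection{Energy functionals}
Let $\bP(t)$ be the mean of $P$, and define
\[
p=\frac{P-\bP}\ep,\quad\tau=\theta-\theta_*,\quad U=\ep u_t,\quad g=\div u,\quad\zeta=(\p_t+u\cdot\na)\log\theta .
\]
The functions $\tau,U,\zeta$ vanish on $\p\Omega$. With $\eta=\|(p_0,u_0)\|_{H^2}+\|\Delta\theta_*\|_{H^1}$, put
\begin{align*}
\cE(t)&=\eta+\|(u,U,g,\zeta)\|_2+\|p\|_{H^1}+\|(\ep p,\ep u,\tau)\|_{H^2},\\
\cD(t)&=\|(u,U,g,\zeta,\theta_t)\|_{H^1}+\|p\|_{H^2}+\|(\ep u,\tau)\|_{H^3},\\
\cN(T)&=\sup_{[0,T]}\cE+\|\cD\|_{L^2(0,T)} .
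\end{align*}
The time $T$ may be long, but a growing solution is dominated by its recent past. To use this we introduce
\[
R=R(T)=\sup_{t\le T}e^{(T-t)/\ell}\cN(t),\qquad\ell=\sqrt\ep\,|\log\ep|^2 .
\]
Until the end of Section 5 we assume that $\ep$ is small, that the solution exists on $[0,T]$, and that
\begin{equation}\label{boot}
R(T)\le\ep^{-\alpha}.
\end{equation}

The constants in $\ls$ do not depend on $\ep$, $T$ or the solution. We write $X\lp Y$ if $X\ls(|\log\ep|+R)^kY$ for an absolute constant $k$. This notation is used finitely many times. For small $\alpha$, therefore, each bound $X\lp\ep^cY$ below with $c>0$ implies $X\ls\ep^{c/2}Y$. The letter $\delta$ denotes a positive absolute constant, which may decrease from line to line and does not depend on $\alpha$. We finally require $4\alpha<\delta$.

We also use the time $s=t/\sqrt\ep$, and put $S=T/\sqrt\ep$. Let $E_\omega$ be the space of $G$-invariant modes of frequency $\omega$, and $\Pi_\omega$ the orthogonal projection onto it.

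\begin{prop}[Control by finitely many modes]\label{LY}
For every $\iota>0$ there are $\omega_1\ge\omega_0$ and $C_\iota$ such that
\[
\cN(T)^2\le\iota\int_0^S\cN^2ds+C_\iota\Big((1+S)\eta^2+\sum_{\omega\le\omega_1}\int_0^S\|\Pi_\omega p\|_2^2\,ds+\ep^\delta R^2\Big).
\]
\end{prop}

\begin{prop}[Amplitude law]\label{amp}
For each frequency $\omega$ there is a continuous function $z_\omega(t)\in E_\omega\otimes\mathbb C$, defined independently of $T$, such that, with constants depending on $\omega$,
\begin{gather}
\|z_\omega\|_2\ls\cE,\qquad\|\Re z_\omega-\Pi_\omega p\|_2\ls\ep^{1/4}\cE,\label{z1}\\
\|z_\omega(T)\|_2^2=\|z_\omega(0)\|_2^2+2\int_0^S\cG_\omega(z_\omega)\,ds+O(\ep^\delta R^2).\label{z2}
\end{gather}
If $T\ge2\pi\ep/\omega$, then for each $t_1\in[0,T]$ there is $t\in[0,T]$ with $|t-t_1|\le2\pi\ep/\omega$ and
\begin{equation}\label{z3}
\|z_\omega(t_1)\|_2\ls\|u(t)\|_2+\eta+\ep^\delta R .
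\end{equation}
\end{prop}

\subsection{Main strategy}\

\textbf{Step 1. Bounds which do not see the layer.} We estimate $u$ in $L^6(Q_T)$ by duality, as in the theory of very weak Stokes solutions. This replaces the missing Lipschitz bound.

\textbf{Step 2. One time derivative.} The singular terms cancel if $U$ is paired with the \emph{partial} derivative of the pressure and the \emph{material} derivative of the temperature. The only loss is $\|\na u\|_{L^2(Q_T)}$.

\textbf{Step 3. Spatial derivatives.} These are recovered by a version, uniform in $\ep$, of the argument of Matsumura and Nishida \cite{MN}.

\textbf{Step 4. The kinetic energy.} We bound $\|\na u\|_{L^2(Q_T)}$ and find that each term of size $\ep^{-1/2}$ contains a weak norm of $p$ or $u$. This leads to Proposition \ref{LY}.

\textbf{Step 5. The amplitudes.} Following the idea of \cite{DGLM}, we test the equations against modes corrected by boundary layers. Here the thermal layer forces the viscous one.

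\section{Estimate of $\cN$}

\subsection{Preliminary bounds}
We have $\cE(t)\le R(t)\le e^{-(T-t)/\ell}R$. Summing over intervals of length $\ell$, we get
\begin{equation}\label{time}
\|\cE\|_{L^q(0,T)}\le\|R(\cdot)\|_{L^q(0,T)}\lp\ep^{1/(2q)}R\quad(q>0),\qquad\|\cD\|_{L^1(0,T)}\lp\ep^{1/4}R .
\end{equation}
By interpolation,
\begin{equation}\label{L3}
\|f\|_2\ls\cE\ \text{ and }\ \|f\|_{H^1}\ls\cD\quad\Longrightarrow\quad\|f\|_{L^3(Q_T)}\lp\ep^{1/24}R .
\end{equation}
The equations give
\begin{gather}
P_t/P=\zeta-g-u\cdot\na\log P,\qquad P(c_v\zeta+g)=\kappa\Delta\theta+\ep^2\Phi,\qquad|\Omega|\bP'=\int_\Omega P\zeta,\label{id1}\\
\kappa\Delta\theta=c_pP\zeta-P_t-\ep n_0,\qquad\gamma\bP g=-P_t+(\gamma-1)\kappa\Delta\theta+\ep n_1,\label{id2}
\end{gather}
where $n_0=u\cdot\na p+\ep\Phi$ and $n_1=(\gamma-1)\ep\Phi-u\cdot\na p-\gamma pg$.

Interpolation between $H^1$ and $H^2$ gives $\|\ep p\|_\infty+\|\ep\na p\|_3\ls\ep^{1/2}\cE$. The last identity in \eqref{id1} then yields $|\bP'|\ls\cE$ and $|\bP-1|\lp\ep^{1/2}R$. Also $\|\tau\|_{H^1}\le\|\cD\|_{L^1}\lp\ep^{1/4}R$. Interpolating again, and using the trace inequality for $\p_n\tau$, we obtain
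\begin{equation}\label{close}
\|(\tau,\rho-\rho_*)\|_\infty+\|\na(\tau,\rho-\rho_*)\|_3+\|\Delta\tau\|_*\lp\ep^{1/8}R .
\end{equation}
In particular $\rho,\theta,P$ and their inverses are uniformly bounded multipliers on $L^2$ and $H^1$. Every bound at time $t$ can be applied with $T=t$, and so holds with $R(t)$ in place of $R$.

\begin{lem}\label{vel}
With $F=\ep u\cdot\na u$, we have
\begin{gather}
\|u\|_{L^6(Q_T)}\lp\ep^{1/12}R,\qquad\|u\|_6\lp\ep^{-1/4}R,\qquad\|u\|_\infty+\|\na u\|_3\lp\ep^{-5/8}R,\label{u6}\\
\|F\|_{L^\infty_TL^2\cap L^2_TH^1}\lp\ep^{1/8}R,\qquad\|(n_0,n_1)\|_{3/2}\ls(\|u\|_6+\cE)\cE,\label{F}\\
\int_0^S\|u\|_2^2\,ds\ls S\eta^2+\int_0^S\|g\|_*^2\,ds+\ep^\delta R^2 .\label{u2}
\end{gather}
\end{lem}
\begin{proof}
For $H\in C_c^\infty(Q_T)$, solve $-\rho w_t-\mu\Delta w+\na\pi=H$ and $\div w=0$, with $w|_{\p\Omega}=0$, $w(T)=0$ and $\int_\Omega\pi=0$. Maximal regularity applies by \eqref{close}. Testing the momentum equation with $w$ removes the singular pressure and gives
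\begin{equation}\label{dual}
\iint u\cdot H=\int_\Omega(\rho u\cdot w)(0)+\iint\rho u\otimes u:\na w-\iint\pi g .
\end{equation}
The norms $\|w_t\|_{L^{6/5}(Q_T)}$, $\|\na w\|_{L^{3/2}(Q_T)}$ and $\|\pi\|_{L^{6/5}_TL^2}$ are bounded by $C\|H\|_{L^{6/5}(Q_T)}$. Writing $w(0)=-\int_0^Tw_t$ and using $\eta\le\cE$, we find
\[
\|u\|_{L^6(Q_T)}\ls\|\cE\|_{L^6(0,T)}+\|u\|_{L^6(Q_T)}^2 .
\]
Continuity in $T$ gives the first bound in \eqref{u6}. The second follows from $\frac d{dt}\|u\|_6^4\ls\ep^{-1}\|u\|_6^3\cD$, and the third from
\begin{equation}\label{GN}
\|u\|_\infty+\|\na u\|_3\ls\|u\|_6^{1/2}\|u\|_{H^2}^{1/2}\le\ep^{-1/2}\|u\|_6^{1/2}\cE^{1/2}.
\end{equation}
These estimates also bound $\|F\|_2$, $n_0$ and $n_1$. The Gagliardo--Nirenberg inequalities give
\[
\|F\|_{H^1}\ls\ep\|u\|_6\|u\|_{W^{2,3}}+\ep\|\na u\|_4^2\ls\ep^{1/4}\|u\|_6^{5/4}\cD^{3/4}.
\]
Since $\|u\|_{L^{10}_TL^6}\lp\ep^{-1/10}R$, this proves \eqref{F}.

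Finally, use \eqref{dual} with the $L^2$ estimate for $w$, which controls $\|\na w\|_{L^\infty_TL^2}$:
\[
\|u\|_{L^2(Q_T)}\ls T^{1/2}\eta+\|g\|_{L^2_T(H^1)'}+\int_0^T\|u\|_4^2\,dt .
\]
The last term is at most $\|u\|_{L^6(Q_T)}^{3/2}\|\cE\|_{L^{2/3}}^{1/2}\lp\ep^{1/2}R$. Squaring and dividing by $\sqrt\ep$ gives \eqref{u2}.
\end{proof}

\begin{lem}\label{temp}
We have $\|u\cdot\na\theta\|_{L^2_TH^1}\ls\|\na u\|_{L^2(Q_T)}+\ep^\delta R$.
\end{lem}
\begin{proof}
Only $\na(u\cdot\na\tau)$ needs an argument. Let $\mathcal P=c_p\rho(\p_t+u\cdot\na)-\kappa\Delta$. By the continuity equation, its adjoint is $-c_p\rho(\p_t+u\cdot\na)-\kappa\Delta$. For functions vanishing at one end of $[0,T]$, we have, uniformly in $T$,
\[
\|\na w\|_{L^\infty(Q_T)}\ls\|w\|_{W^{2,1}_6},\qquad\|\na w\|_{L^{3/2}(Q_T)}\ls\|w\|_{W^{2,1}_{6/5}} .
\]
Since $u$ is small in $L^6(Q_T)$, both operators have maximal regularity for $r=6$ and $r=6/5$.

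By \eqref{id2}, $\tau=\tau_1+\tau_2$, where both terms have zero initial and boundary values and
\[
\mathcal P\tau_1=\bP'+\kappa\Delta\theta_*-c_p\rho u\cdot\na\theta_*,\qquad\mathcal P\tau_2=\ep\big(\p_t(p-p_0)+n_0\big).
\]
Hence $\|\tau_1\|_{W^{2,1}_6}+\|\na\tau_1\|_{L^\infty(Q_T)}\lp\ep^{1/12}R$. By duality, moving $\p_t$ onto the adjoint solution,
\[
\|\tau_2\|_{L^6(Q_T)}\ls\ep\|p-p_0\|_{L^6(Q_T)}+\ep\|n_0\|_{L^6_TL^{3/2}}\lp\ep^{1+1/12}R .
\]
Using \eqref{GN} and $\|\na\tau_2\|_6^2\ls\|\tau_2\|_6\|\tau_2\|_{W^{2,6}}$, we obtain
\[
\|\na(u\cdot\na\tau)\|_2\ls\|u\|_6\|\na^2\tau\|_3+\cD\|\na\tau_1\|_\infty+\Big(\cE\|u\|_6\,\ep^{-1}\|\tau_2\|_6\big(\cD+\|\tau_1\|_{W^{2,6}}\big)\Big)^{1/2}.
\]
By H\"older's inequality, \eqref{time} and \eqref{L3}, each term is $\lp\ep^{1/12}R$ in $L^2(0,T)$.
\end{proof}

\subsection{Energy estimate for the time derivative}
\begin{lem}\label{dt}
The quantity $A=\|(U,g,\zeta)\|_{L^\infty_TL^2}+\|(U,\zeta,\theta_t)\|_{L^2_TH^1}$ satisfies
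\[
A\ls\eta+\|\na u\|_{L^2(Q_T)}+\ep^\delta R .
\]
\end{lem}
\begin{proof}
Put $e_P=u\cdot\na\log P$ and $\varrho=P_t/P-\zeta=-g-e_P$. By \eqref{u6},
\begin{equation}\label{eP}
\|(e_P,\ep^2\Phi)\|_2\lp\ep^{3/8}\cE,\qquad\|(e_P,\ep^2\Phi)\|_{H^1}\lp\ep^{3/8}\cD .
\end{equation}
Apply $\ep\p_t$ to the momentum equation and test with $U$. Apply $\p_t$ to the second identity in \eqref{id1} and test with $\zeta$. Both operations are allowed, since $U,\zeta\in L^2_TH^1_0$ and the equations give $U_t,\zeta_t\in L^2_TH^{-1}$. The singular terms add up to
\[
\int(P_t-P\zeta)g_t=\int P\varrho\,g_t=-\int P\varrho\varrho_t-\int\varrho\,U\cdot\na p-\int P\varrho\,u\cdot\na(\varrho+\zeta).
\]
With $\mathfrak a(v,w)=\int\mu\na v:\na w+(\mu+\lambda)\div v\div w$, we arrive at
\begin{align*}
&\frac12\frac d{dt}\int\big(\rho|U|^2+P\varrho^2+c_vP\zeta^2\big)+\mathfrak a(U,U)+\kappa\int\theta|\na\zeta|^2-\kappa\int\na(u\cdot\na\theta)\cdot\na\zeta\\
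&\quad=\int\Big[P_t\big(\tfrac12\varrho^2-\tfrac{c_v}2\zeta^2-g\zeta\big)-\rho_t(U+F)\cdot U\Big]\\
&\qquad+\int\Big[u\cdot\div(\rho U\otimes U)-\varrho\,U\cdot\na p-P\varrho\,u\cdot\na(\varrho+\zeta)+\ep^2\Phi_t\zeta-\kappa\zeta\na\theta\cdot\na\zeta\Big].
\end{align*}
In the first integral on the right, every factor is $\lp\ep^{1/24}R$ in $L^3(Q_T)$. This follows from \eqref{L3}, Lemma \ref{vel} and $\|\rho_t\|_3\ls\|(g,u)\|_3+\|u\|_6\cE$. For the second integral we use $\ep^2|\Phi_t|\ls|\ep\na u||\na U|$ and $\|(\ep\na u,\na\tau)\|_6\ls\cE$. It is then bounded by
\[
C\cE\cD+C(\|u\|_6+\cE)\,\|(U,\varrho,\zeta)\|_3\,\cD .
\]
The time integral of the right side is therefore $\lp\ep^{1/8}R^2$. The initial energy is $O(\eta^2)$ by the equations. We conclude with Lemma \ref{temp}, \eqref{eP} and $\theta_t=\theta\zeta-u\cdot\na\theta$.
\end{proof}

\subsection{Recovering the spatial derivatives}
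Let $\cL^{-1}$ be the inverse of $\cL$ with the Dirichlet condition, and put $\cK=\div\cL^{-1}\na$. This operator is bounded on each $H^k$. The momentum equation reads
\begin{equation}\label{lame}
\ep u=\cL^{-1}\big(\na p+\rho(U+F)\big),\qquad\text{so that}\qquad\ep g=\cK p+\div\cL^{-1}\big(\rho(U+F)\big).
\end{equation}
Let $(Z_i)$ be a finite family generating the smooth vector fields tangent to $\p\Omega$, and put
\[
\langle f,h\rangle=\int\Delta f\Delta h+\sum_{i,j}\int Z_iZ_jf\,Z_iZ_jh .
\]

\begin{lem}\label{coer}
We have $\|f\|_{H^2}^2\ls\langle f,f\rangle+\|f\|_{H^1}^2$ and $\langle\cK f,f\rangle\ge c\|f\|_{H^2}^2-C\|f\|_{H^1}^2$.
\end{lem}
\begin{proof}
The $Z_i$ give all derivatives in the interior. In boundary normal coordinates, $\Delta f$ and the $Z_iZ_jf$ control the purely normal and purely tangential second derivatives, up to lower order terms. The mixed derivatives follow by reflection and Plancherel's theorem. This proves the first bound.

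For the second, let $v=\cL^{-1}\na f$. Taking the divergence of $\cL v=\na f$ gives $(2\mu+\lambda)\Delta\cK f=\Delta f$. Next, $\int f\cK f=\mathfrak a(v,v)\gtrsim\|\na f\|_{H^{-1}}^2$, and by Ne\v cas' inequality this controls the squared $L^2$ norm of $f$ minus its mean. Since $Z_iv$ vanishes on $\p\Omega$,
\[
[Z_i,\cK]f=[Z_i,\div]v+\div\cL^{-1}\big([Z_i,\na]f+[\cL,Z_i]v\big).
\]
Thus $[Z_i,\cK]$ is bounded on $L^2$ and on $H^1$, and $[Z_iZ_j,\cK]$ maps $H^1$ to $L^2$. It remains to apply the $L^2$ coercivity to $Z_iZ_jf$, whose mean is $O(\|f\|_2)$.
\end{proof}

\begin{lem}\label{space}
We have $\cN(T)\ls\eta+\|u\|_{L^\infty_TL^2}+\|\na u\|_{L^2(Q_T)}+\ep^\delta R$.
\end{lem}
\begin{proof}
Put $A_1=A+\eta+\ep^\delta R$, $A_2=\|g\|_{L^2_TH^1}$ and $A_3=\|\ep p\|_{L^\infty_TH^2}+\|p\|_{L^2_TH^2}$. Elliptic regularity in \eqref{id1}, together with \eqref{time} and \eqref{eP}, gives
\begin{equation}\label{tau}
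\|\tau\|_{L^\infty_TH^2}\ls A_1,\qquad\|\tau\|_{L^2_TH^3}\ls A_1+A_2 .
\end{equation}

\underline{The pressure in $H^2$.} Let $\mathsf E$ be an extension operator to $\mathbb R^3$, bounded on $H^k$ for $0\le k\le3$. Let $J$ be $\mathsf E$ followed by mollification at scale $\ep$. Then $J$ is bounded on these spaces, and for $0\le k\le2$
\[
\ep\|Jf\|_{H^{k+1}}\ls\|f\|_{H^k},\qquad\|f-Jf\|_{H^k}\ls\ep\|f\|_{H^{k+1}} .
\]
Set $l=\log(\theta/\theta_*)$ and $q=\log(\rho\theta_*)+Jl=\log P-(l-Jl)$. The continuity equation gives
\[
q_t+u\cdot\na q=-g+n_2,\qquad n_2=Jl_t+u\cdot\na(\log\theta_*+Jl).
\]
By the usual product and composition estimates,
\[
\ep\|n_2\|_{H^2}\ls\|\theta_t\|_{H^1}+\cE+\cE^{3/2}\cD^{1/2}+\ep\|u\|_\infty\cD,
\]
so $\|\ep n_2\|_{L^2_TH^2}\ls A_1$. Similarly $q=\log\bP+\ep(p+r)$, with $\|r\|_{H^2}\ls\ep^\delta\|p\|_{H^2}+\|\tau\|_{H^3}$. Since $\langle\cdot,\cdot\rangle$ vanishes on constants, \eqref{lame} yields
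\[
\frac12\frac d{dt}\langle q,q\rangle+\langle\cK p,p+r\rangle=\big\langle\ep n_2-\div\cL^{-1}(\rho(U+F)),\,p+r\big\rangle-\langle u\cdot\na q,q\rangle .
\]
The last term is understood after commutation and integration by parts, as for any transport equation. Because $\|\na q\|_{H^1}\ls\min(\cE,\ep\cD)$, it is bounded by
\[
C\big(\|u\|_{W^{1,\infty}}+\|u\|_{W^{2,3}}\big)\|\na q\|_{H^1}^2\ls\ep^{-1}(\cE\cD)^{1/2}\,\cE^{1/2}(\ep\cD)^{3/2}=\ep^{1/2}\cE\cD^2 .
\]
Lemma \ref{coer}, Young's inequality and \eqref{tau} now give
\[
\sup_{[0,T]}\langle q,q\rangle^{1/2}+\|p\|_{L^2_TH^2}\ls A_1+A_2 .
\]
Also $\|\ep p\|_{H^2}\ls\langle q,q\rangle^{1/2}+\|\tau\|_{H^2}+\ep\cE$. Therefore $A_3\ls A_1+A_2$.

\underline{The divergence.} Let $(f,h)_1=(\mathsf Ef,\mathsf Eh)_{H^1(\mathbb R^3)}$, so that $|(f,h)_1|\ls\|f\|_2\|h\|_{H^2}$. Take this product of $g$ with
\[
g=\zeta-e_P-\bP'/\bP-\p_t\log(P/\bP),
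\]
and integrate the last term by parts in time. Since $\|g_t\|_2\|\log(P/\bP)\|_{H^2}\ls\|U\|_{H^1}\|p\|_{H^2}$, we get $A_2^2\ls A_1A_2+A_1A_3$. It follows that $A_2+A_3\ls A_1$.

\underline{The remaining norms.} The Stokes estimate for $\cL^{-1}\na p$, whose divergence is $\cK p$, gives $\|p\|_{H^1}\ls\|\cK p\|_{H^1}$. Split $\cK p=J\cK p+(1-J)\cK p$ and use \eqref{lame} in the first term. We obtain
\[
\|p\|_{H^1}\ls\|g\|_2+\|U+F\|_2+\ep\|p\|_{H^2}\ls A_1 .
\]
Finally \eqref{lame} bounds $\ep u$ in $L^\infty_TH^2\cap L^2_TH^3$ by $CA_1$. Lemma \ref{dt} completes the proof.
\end{proof}

\subsection{The kinetic energy and the proof of Proposition \ref{LY}}
Let $d$ be smooth, positive in $\Omega$, and equal to the distance to $\p\Omega$ near the boundary. Put $y=d/\sqrt\ep$. For fixed $c>0$, the trace inequality on the level sets of $d$ and Hardy's inequality give
\begin{equation}\label{layer}
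\|e^{-cy}f\|_2\ls\ep^{1/4}\|f\|_2^{1/2}\|f\|_{H^1}^{1/2},\qquad\|e^{-cy}f\|_2\ls\ep^{1/2}\|\na f\|_2\ \text{ if }f\in H^1_0 .
\end{equation}
The corresponding $L^1$ norms gain a further factor $\ep^{1/4}$.

The kinetic energy satisfies $\frac12\frac d{dt}\int\rho|u|^2+\mathfrak a(u,u)=\ep^{-1}\int pg$. Let $\chi=e^{-y}$. In the second identity of \eqref{id2}, we express $\chi\Delta\theta$ by the first one:
\[
g=-\frac{1+(\gamma-1)\chi}{\gamma\bP}(\bP'+\ep p_t)+\frac{\chi P\zeta}{\bP}+f+\ep\frac{n_1-(\gamma-1)\chi n_0}{\gamma\bP},\qquad f=\frac{\kappa(1-\chi)\Delta\theta}{c_p\bP}.
\]
We multiply by $p/\ep$, integrate, and set $\mathsf w=\|u\|_2+(\|p\|_2\cE)^{1/2}$.

$\bullet$ The term with $p_t$ equals $-\frac d{dt}\int\frac{1+(\gamma-1)\chi}{2\gamma\bP}p^2+O(\cE^3)$.

$\bullet$ Since $\int p=0$, the terms with $\bP'$ and $\zeta$ are $O\big((\ep^{-1/2}\cE+\ep^{-1/4}\cD)\mathsf w\big)$ by \eqref{layer}.

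$\bullet$ The terms with $n_0,n_1$ are $O\big((\|u\|_6+\cE)\cE^2\big)$.

$\bullet$ For the term with $f$, let $b\in H^1_0$ solve the stationary Stokes system with zero force and with divergence equal to $f$ minus its mean. Then $\|b\|_{H^1}\ls\|f\|_2\ls\cE$. By duality, \eqref{close} and \eqref{layer},
\[
\|b\|_2\ls\|f\|_*\ls\eta+\ep^\delta R,\qquad\|b_t\|_2\ls\|f_t\|_*\ls\ep^{-1/4}\cD+\cE^2 .
\]
The last bound holds because $(1-\chi)\xi\in H^1_0$, with norm $O(\ep^{-1/4}\|\xi\|_{H^1})$, for every $\xi\in H^1$. The momentum equation gives
\[
\ep^{-1}\int pf=\frac d{dt}\int\rho u\cdot b-\int\rho u\cdot b_t-\int\rho u\otimes u:\na b+\mathfrak a(u,b).
\]

Integrating in time and using \eqref{time}, \eqref{L3} and \eqref{u6}, we find
\[
\|u\|_{L^\infty_TL^2}^2+\|\na u\|_{L^2(Q_T)}^2\ls\eta^2+\ep^\delta R^2+\cN(T)\Big(\int_0^S\mathsf w^2ds\Big)^{1/2}+\int_0^S\cE\mathsf w\,ds .
\]
As $\mathsf w\ls\cE$, Lemma \ref{space} and Young's inequality give
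\begin{equation}\label{Nw}
\cN(T)^2\ls\eta^2+\ep^\delta R^2+\int_0^S\cE\mathsf w\,ds .
\end{equation}

It remains to remove $u$ from $\mathsf w$. Let $f_*$ be the right side of the first equation in \eqref{prep}. It is independent of time and of size $O(\eta)$. Subtracting the mean in \eqref{id2}, and dividing the momentum equation by $\rho$, we get the acoustic system
\begin{equation}\label{ac}
\ep p_t+\gamma g=f_*+r_1,\quad\ep u_t+\theta_*\na p=r_2,\qquad\|r_1(t)\|_*\lp\ep^{1/8}R(t),\quad\int_0^S\|r_2\|_2\,ds\lp\ep^{1/8}R .
\end{equation}
The bounds follow from \eqref{time}, \eqref{close}, Lemma \ref{vel} and $\ep\|u\|_{H^2}\ls\ep^{1/2}\cD$. Take the $(H^1)'$ product of the first equation with $g$ and integrate by parts in time. Since $\|\ep g_t\|_*\ls\|U\|_2$,
\[
\int_0^S\|g\|_*^2\,ds\ls S\eta^2+\ep^\delta R^2+\int_0^S\cE\|p\|_2\,ds .
\]
By \eqref{u2}, the same bound holds for $\int_0^S\mathsf w^2ds$. We insert it into \eqref{Nw} and apply Young's inequality twice. Proposition \ref{LY} then follows from
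\[
\|p\|_2^2\le\sum_{\omega\le\omega_1}\|\Pi_\omega p\|_2^2+C\omega_1^{-2}\cE^2 ,
\]
with $\omega_1$ large. \qed

\section{Boundary layers and the amplitude law}

\subsection{Corrected modes}
Fix a real $\varphi\in E_\omega$. Near $\p\Omega$ we use the nearest boundary point and $y=d/\sqrt\ep$ as coordinates. Functions on $\p\Omega$ are extended constantly along the normals. Layer profiles are multiplied by a fixed cutoff, which produces only exponentially small errors. With $\rho_b=1/\theta_b$, put
\[
k_\mu=e^{i\pi/4}\sqrt{\omega\rho_b/\mu},\qquad k_\kappa=\sqrt{\mathrm{Pr}}\,k_\mu,\qquad\varphi^\flat=e^{-k_\kappa y}\varphi|_{\p\Omega}.
\]
Let $W^\flat$ be the decaying solution of
\begin{equation}\label{W}
W^\flat-k_\mu^{-2}\p_y^2W^\flat=\varphi^\flat\ng\theta_b,\qquad W^\flat|_{y=0}=-\theta_b\ng\varphi .
\end{equation}
Explicitly,
\[
W^\flat=-\theta_b\ng\varphi\,e^{-k_\mu y}+\varphi\ng\theta_b\,\frac{e^{-k_\kappa y}-e^{-k_\mu y}}{1-\mathrm{Pr}},
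\]
where the fraction is $\frac12k_\mu ye^{-k_\mu y}$ if $\mathrm{Pr}=1$. This field is tangent to the level sets of $d$, so $\div W^\flat=O(e^{-cy})$. Moreover
\begin{equation}\label{intW}
\int_0^\infty W^\flat dy=\frac{\beta\varphi\ng\theta_b}{k_\kappa}-\frac{\theta_b\ng\varphi}{k_\mu}.
\end{equation}
Both $W=\theta_*\na\varphi+W^\flat$ and $\varphi-\varphi^\flat$ vanish on $\p\Omega$. Define
\[
X=\int p\varphi,\qquad Y=\int\rho u\cdot W,\qquad I=\kappa\int(\varphi-\varphi^\flat)\Delta\theta,\qquad z=X+(\gamma-1)\int p\varphi^\flat+\frac{\gamma Y+(\gamma-1)I}{i\omega}.
\]
The profiles are $O(\ep^{1/4})$ in $L^2$, and hence
\begin{equation}\label{zapp}
z=X-\frac i\omega\Big(\gamma\int\rho\theta_*u\cdot\na\varphi+(\gamma-1)\kappa\int\varphi\Delta\theta\Big)+O(\ep^{1/4}\cE).
\end{equation}

\begin{lem}\label{zeq}
Let $\varpi=\ep^{-1/2}(\bP-\rho\theta_*)$. There is a constant $c_\varphi=O(\eta)$ such that
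\begin{equation}\label{zs}
\p_sz=\frac{i\omega}{\sqrt\ep}z+\Lambda_\varphi(p)+c_\varphi+\gamma\int\varpi\,u\cdot\na\varphi+r,\qquad\int_0^S|r|\,ds\lp\ep^{1/8}R .
\end{equation}
Here $\Lambda_\varphi$ is a linear form, independent of time and uniformly bounded on $H^1$. For fixed smooth $\xi$,
\begin{equation}\label{Lam}
\Lambda_\varphi(\xi)=-\frac{e^{i\pi/4}}{\omega^{3/2}}\int_{\p\Omega}\sqrt{\theta_b}\Big[\gamma\sqrt\mu\,\theta_b\ng\varphi\cdot\ng\xi+\sqrt{\kappa/c_p}\big((\gamma-1)\omega^2\varphi\xi-\gamma\beta\varphi\ng\xi\cdot\ng\theta_b\big)\Big]+O(\sqrt\ep).
\end{equation}
\end{lem}
\begin{proof}
We write $\equiv$ for equality up to a function whose $L^1(0,T;dt)$ norm is $\lp\ep^{9/8}R$. By \eqref{time}, this allows us to discard every term that is $\lp\ep^{5/8}R(t)+\ep^{7/8}\cD+\ep^{3/2}\cD^2$.

\underline{The pressure.} Since $\int\varphi=0$ and $\ep\|n_1\|_1\lp\ep^{3/4}R(t)$, identity \eqref{id2} gives
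\[
\ep X'\equiv\gamma\bP\int u\cdot\na\varphi+(\gamma-1)\kappa\int\varphi\Delta\theta .
\]

\underline{The momentum.} We have $\ep\Delta W=\p_y^2W^\flat+O(\ep+\sqrt\ep e^{-cy})$ and $\div W=O(1)$. By \eqref{layer}, $\ep\int|u|^2|\na W|\ls\ep\cE^2+\ep^{3/2}\cD^2$. Testing the momentum equation with $W$ and using \eqref{mode}, we get
\[
\ep Y'\equiv-\frac{\omega^2}\gamma X-\int\na p\cdot W^\flat+\mu\int u\cdot\p_y^2W^\flat .
\]

\underline{The temperature.} Green's formula gives $I'=\kappa\int\Delta(\varphi-\varphi^\flat)\theta_t$. Also
\[
\ep\kappa\Delta(\varphi-\varphi^\flat)=-i\omega c_p\rho_b\varphi^\flat+O(\ep+\sqrt\ep e^{-cy}).
\]
By \eqref{close} and \eqref{layer},
\begin{equation}\label{freeze}
\int e^{-cy}\Big[\big(|\rho-\rho_b|+d\big)\big(|u|+|\theta_t|\big)+|u||\na\tau|\Big]\lp\ep^{7/8}\cD .
\end{equation}
For the last term we used $\|e^{-cy}\na\tau\|_2\lp\ep^{3/8}R$. Together with \eqref{id2}, this gives
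\[
\ep I'\equiv-i\omega\int\varphi^\flat c_p\rho\theta_t\equiv-i\omega\int\varphi^\flat\big(\kappa\Delta\theta+\bP'+\ep p_t-c_p\rho_b\,u\cdot(\na\theta_*)|_{\p\Omega}\big).
\]
The normal part of $\na\theta_*$ can be dropped. Indeed, with $n=-\na d$ and any smooth function $m$ on $\p\Omega$,
\[
me^{-k_\kappa y}n=\sqrt\ep\,\na(me^{-k_\kappa y}/k_\kappa)+O(\sqrt\ep e^{-cy}).
\]
After an integration by parts, the product of this field with $u$ has integral $O(\ep^{3/4}\|(g,u)\|_2)$. Therefore
\[
\frac{\ep I'}{i\omega}+\ep\frac d{dt}\int p\varphi^\flat\equiv I-\kappa\int\varphi\Delta\theta-\bP'\int\varphi^\flat+c_p\int\rho_b\varphi^\flat u\cdot\ng\theta_b .
\]

\underline{The sum.} The terms $\int\varphi\Delta\theta$ cancel. Since $(\gamma-1)c_p=\gamma$ and $\mu/(i\omega)=\rho_bk_\mu^{-2}$, equation \eqref{W} shows that the layer terms containing $u$ add up to $\gamma\int\rho_bu\cdot W^\flat$. By \eqref{freeze}, this is $\equiv\gamma Y-\gamma\int\rho\theta_*u\cdot\na\varphi$. We obtain
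\[
\ep z'\equiv i\omega z+\gamma\int(\bP-\rho\theta_*)u\cdot\na\varphi-(\gamma-1)\bP'\int\varphi^\flat+\sqrt\ep\,\Lambda_\varphi(p),
\]
where
\[
\Lambda_\varphi(\xi)=\frac i{\sqrt\ep}\Big(\frac\gamma\omega\int\na\xi\cdot W^\flat-(\gamma-1)\omega\int\xi\varphi^\flat\Big).
\]
Taking the mean in \eqref{id2} shows that $\bP'$ is a constant of size $O(\eta)$, up to an error $\lp\ep^{1/8}R(t)$. Since $\int\varphi^\flat=O(\sqrt\ep)$, this proves \eqref{zs}.

The bound for $\Lambda_\varphi$ on $H^1$ follows from $\int\na\xi\cdot W^\flat=-\int\xi\div W^\flat$ and \eqref{layer}. Formula \eqref{Lam} follows from \eqref{intW}, because $i/k_\mu=e^{i\pi/4}\sqrt{\mu\theta_b/\omega}$ and $i/k_\kappa=e^{i\pi/4}\sqrt{\kappa\theta_b/(c_p\omega)}$.
\end{proof}

\subsection{Proof of Proposition \ref{amp}}
Let $(\varphi_j)$ be a real orthonormal basis of $E_\omega$. Let $z_j$ be the corresponding amplitudes, and put $z_\omega=\sum z_j\varphi_j$. Then \eqref{z1} follows from \eqref{zapp}.

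We have $\varpi(0)=-\sqrt\ep p_0$ and $\p_s\varpi=\bP'-\theta_*\rho_t$, with $\|\rho_t\|_2\ls(1+\|u\|_6)\cE$. By \eqref{time}, \eqref{u6} and \eqref{zs},
\begin{equation}\label{slow}
\|\varpi(0)\|_2+\int_0^S\|\p_s\varpi\|_2\,ds\lp R,\qquad\int_0^S\Big|\p_sz_j-\frac{i\omega}{\sqrt\ep}z_j\Big|\,ds\lp R .
\end{equation}
For $s_1\in[0,S]$ define
\[
\Psi_j(s_1)=\int_{s_1}^S\bar z_j\,p\,ds,\qquad V_j(s_1)=\int_{s_1}^S\bar z_j\,u\,ds .
\]
By \eqref{slow}, $|\int_{s_1}^S\bar z_j\,ds|\lp\sqrt\ep R$ and $|\int_{s_1}^S\bar z_j\bar z_k\,ds|\lp\sqrt\ep R^2$. Multiply \eqref{ac} by $\bar z_j$ and integrate by parts, recalling that $\ep\p_t=\sqrt\ep\p_s$. This gives
\[
\|i\omega\Psi_j+\gamma\div V_j\|_*+\|i\omega V_j+\theta_*\na\Psi_j\|_2\lp\ep^{1/8}R^2 .
\]
Since $V_j\in H^1_0$, the function $\Psi_j$ satisfies the weak form of \eqref{mode} up to an error of this size in $(H^1)'$. By the Fredholm alternative for $G$-invariant functions, $\Psi_j-\Pi_\omega\Psi_j$ is equally small in $H^1$. We compute $\Pi_\omega\Psi_j$ from \eqref{z1}, writing $\Re z_\omega=\frac12(z_\omega+\bar z_\omega)$. Uniformly in $s_1$, the result is
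\begin{equation}\label{avg}
\Big\|\Psi_j-\frac12\int_{s_1}^S\bar z_jz_\omega\,ds\Big\|_{H^1}+\Big\|V_j-\frac{i\theta_*}{2\omega}\int_{s_1}^S\bar z_j\na z_\omega\,ds\Big\|_2\lp\ep^{1/8}R^2 .
\end{equation}

Now multiply \eqref{zs} by $2\bar z_j$, sum over $j$, integrate in $s$ and take real parts. The terms $c_{\varphi_j}$ and $r$ contribute $O(\ep^\delta R^2)$. By \eqref{avg} and \eqref{Lam},
\[
2\Re\sum_j\Lambda_{\varphi_j}(\Psi_j(0))=2\int_0^S\cG_\omega(z_\omega)\,ds+O(\ep^\delta R^2).
\]
Fubini's theorem turns the remaining term into
\[
2\gamma\Re\sum_j\Big(\int_\Omega\varpi(0)V_j(0)\cdot\na\varphi_j+\int_0^S\!\!\int_\Omega\p_s\varpi(s_1)\,V_j(s_1)\cdot\na\varphi_j\,dx\,ds_1\Big).
\]
By \eqref{avg}, the main part of $\sum_jV_j\cdot\na\varphi_j$ is $\frac{i\theta_*}{2\omega}\int_{s_1}^S|\na z_\omega|^2ds$, which is purely imaginary. Since $\varpi$ is real, \eqref{slow} shows that this term is $O(\ep^\delta R^2)$ too. This proves \eqref{z2}.

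Finally, consider an interval of length $2\pi\ep/\omega$ in $[0,T]$ containing $t_1$. On it, \eqref{zs} gives
\[
z_j(t)=e^{i\omega(t-t_1)/\ep}z_j(t_1)+O(\ep^\delta R).
\]
Choose $j$ with $|z_j(t_1)|$ largest, and then $t$ such that the main term is purely imaginary. By \eqref{zapp} and \eqref{close}, $|\Im z_j|\ls\|u\|_2+\eta+\ep^\delta R$. This proves \eqref{z3}. \qed

\section{Proof of the main theorems}

In all cases $R(0)\ls\eta\ls1$. Let $T_1$ be the supremum of the times $T$ such that the solution exists on $[0,T]$ and satisfies \eqref{boot}, and put $S_1=T_1/\sqrt\ep$. If $T_1<\infty$, then \eqref{close} and the local theory extend the solution beyond $T_1$. By continuity, $R(T_1)=\ep^{-\alpha}$ in that case.

\begin{proof}[Proof of Theorem \ref{thmB}]
We use a bootstrap around the fastest modes, in the spirit of \cite{GS}. Here $\eta\simeq a$. By \eqref{om0} and the simplicity assumption, there is $\sigma'\in(0,\sigma)$ such that $\cG_\omega(z)\le\sigma'\|z\|_2^2$ on every eigenspace other than those of rate $\sigma$. Apply Proposition \ref{LY} with $\iota=\sigma'$.

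Let $m_+$ be the sum of $\|z_\omega\|_2^2$ over the modes of rate $\sigma$, and $m_-$ the sum over the other $\omega\le\omega_1$. By \eqref{z1} and the choice of $\psi$, $m_+(0)\simeq a^2$. Regard all quantities as functions of $s$, and set
\[
M_+=\frac{m_+(0)}{2\sigma}+\int_0^sm_+,\qquad M_-=\int_0^sm_-,\qquad M=\int_0^s\cN^2 .
\]
For $s<S_1$, Propositions \ref{LY} and \ref{amp} give
\begin{gather}
|\p_sM_+-2\sigma M_+|\le C\ep^\delta R^2,\qquad\p_sM_-\le2\sigma'M_-+C(a^2+\ep^\delta R^2),\label{o1}\\
\cN^2=\p_sM\le\sigma'M+C\big((1+s)a^2+M_++M_-+\ep^\delta R^2\big).\label{o2}
\end{gather}
Suppose that $R^2\le KM_+$ on an initial interval, as is the case for large $K$. When $\ep^\delta K$ is small, we then have $\p_sM_+\ge(\sigma+\sigma')M_+$, so that
\begin{equation}\label{o3}
M_+(s')\le e^{-(\sigma+\sigma')(s-s')}M_+(s),\qquad s'\le s .
\end{equation}
In particular $(1+s)a^2\ls M_+$. Since $\sigma+\sigma'>2\sigma'$, Gronwall's lemma in \eqref{o1} and \eqref{o2} gives successively $M_-\ls M_+$, $M\ls M_+$ and $\cN^2\ls M_+$. Because $\sqrt\ep/\ell\to0$, \eqref{o3} then gives $R^2\ls M_+$. None of these constants depends on $K$. For $K$ large and $\ep$ small, the bound $R^2\le KM_+$ therefore holds on all of $[0,S_1)$.

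It follows that $m_+=\p_sM_+=(2\sigma+O(\ep^\delta))M_+$. As $m_+\ls R^2$, we have $R^2\simeq m_+\simeq M_+$. Hence $S_1$ is finite, $m_+(S_1)\simeq\ep^{-2\alpha}$, and
\[
(\sigma+O(\ep^\delta))S_1=\log(\ep^{-\alpha}/a)+O(1).
\]
By \eqref{z3}, there is $t_\ep\le T_1$ with $T_1-t_\ep=O(\ep)$ and $\|u(t_\ep)\|_2\gtrsim\ep^{-\alpha}$. This implies \eqref{blow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\Omega$ and $\theta_*$ from Proposition \ref{shell}. By density, there is an axisymmetric $\psi\in C_c^\infty(\Omega)$ of mean zero which is not orthogonal to a mode of maximal rate. Apply Theorem \ref{thmB} with $a=e^{-\sigma t_0/\sqrt\ep}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $G$ be trivial. Take $\theta_*$ and a normalized simple mode $\varphi$, of rate $\sigma>0$, from Proposition \ref{spot}. Let $v_0$ be a smooth solution of \eqref{prep}, obtained for instance from the Stokes system.

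Let $m_0=\|z_\omega\|_2^2$ for this mode. By \eqref{z1}, $m_0(0)\ge\frac34\ep^{2\alpha}$. For $s<S_1$, the error in \eqref{z2} is $O(\ep^{\delta-2\alpha})=o(\ep^{2\alpha})$. Hence
\[
m_0(s)\ge\tfrac12\ep^{2\alpha}+2\sigma\int_0^sm_0,\qquad\text{and so}\qquad m_0(s)\ge\tfrac12\ep^{2\alpha}e^{2\sigma s}.
\]
Since $m_0\ls\ep^{-2\alpha}$, we get $S_1\le C_1|\log\ep|$. Thus $T_1\le\ell$, and $\cN(T_1)\ge e^{-1}\ep^{-\alpha}$.

Apply Proposition \ref{LY} with $\iota=\alpha/(4C_1)$, and let $m=\sup_{[0,T_1]}\sum_{\omega\le\omega_1}\|z_\omega\|_2^2$. Gronwall's lemma gives
\[
\ep^{-2\alpha}\ls\cN(T_1)^2\ls e^{\iota S_1}(1+S_1+S_1m).
\]
It follows that $m\gtrsim\ep^{-3\alpha/2}$. Since $m\ls\ep^{-2\alpha}$, it also follows that $S_1\gtrsim1$, so \eqref{z3} applies. We obtain $t_\ep\le T_1$ with $\|u(t_\ep)\|_2\gtrsim\ep^{-3\alpha/4}$, which implies \eqref{blow}.
\end{proof}

\end{document}
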